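\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand\calO{\mathcal O}
\newcommand\calN{\mathcal N}
\newcommand\calK{\mathcal K}
\newcommand\calE{\mathcal E}
\newcommand\calM{\mathcal M}
\newcommand\calZ{\mathcal Z}
\newcommand\FF{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\grm{\mathfrak m}
\newcommand\bfc{\mathbf c}
\newcommand\bfF{\mathbf F}
\newcommand\bfG{\mathbf G}
\newcommand\sZ{\mathsf Z}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\dv{div}

\begin{document}
\title{A mass formula for rank two bundles on surfaces over finite fields}
\author{Claude}
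\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Siegel's mass formula for an arbitrary smooth projective surface $X$ over $\FF_q$. The number of stable rank two bundles with fixed determinant and large $c_2$ is asymptotic to $\zeta_X^*(2)q^d$, where $d$ is the expected dimension of the moduli space. The restrictions of these bundles to any curve become equidistributed. The constant comes from an Euler product whose local factor is the correction term of the affine Gindikin-Karpelevich formula.

As an application we prove the Manin-Peyre conjecture for maps from a curve to the moduli space of rank two bundles of odd degree on a curve of genus $g\geq2$. There is no restriction on $q$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Put $k=\FF_q$. For a scheme $Y$ of finite type over $k$ we write $\sZ(Y,t)$ for its zeta function, and $\zeta_Y(s)=\sZ(Y,q^{-s})$. If $Y$ is geometrically irreducible of dimension $d$, we set
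$$\zeta_Y^*(d)=\lim_{s\to d}(1-q^{d-s})\zeta_Y(s).$$

A \emph{bundle} is a vector bundle of rank two together with an isomorphism between its determinant and a prescribed line bundle. Isomorphisms of bundles must respect this structure. The \emph{mass} of a groupoid is the sum of $|\Aut|^{-1}$ over its isomorphism classes. Thus a vector bundle with only scalar automorphisms and with the prescribed determinant contributes $1$.

Throughout, $X$ is a smooth projective geometrically connected surface over $k$, with canonical class $K$ and an ample class $H$. Stability means slope stability with respect to $H$, and we may assume that $H$ is very ample. Line bundles are written additively. We fix $\Lambda\in\Pic X$. For a bundle with determinant $\Lambda$ and $c_2=n$ we put
$$\Delta=4n-\Lambda^2,\qquad d_n=\Delta-3\chi(\calO_X).$$
Let $M_n$ be the moduli space of geometrically stable bundles with these invariants. Its expected dimension is $d_n$.

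The letter $c$ stands for a positive constant which may change from line to line. All constants depend only on the data that have been fixed, $q$ included.

\subsection{Siegel's formula}
On a smooth projective geometrically connected curve $C$ of genus $g$, the mass of all bundles with a given determinant is
\begin{equation}\label{siegel}
q^{3g-3}\zeta_C(2)
\end{equation}
(cf. \cite{HN}). Equivalently, $SL(2)$ has Tamagawa number $1$. In Langlands' approach to Tamagawa numbers, the local input is the Gindikin-Karpelevich formula.

\subsection{The affine Gindikin-Karpelevich formula}
Braverman, Garland, Kazhdan and Patnaik \cite{BGKP} extended the Gindikin-Karpelevich formula to loop groups over local fields; see also \cite{BKP}. Besides the expected product over roots, their formula contains a correction $H_0^{-1}$. For the loop group of $SL(2)$ and a residue field with $Q$ elements it is
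\begin{equation}\label{H0}
H_0^{-1}=\prod_{i\geq1}\frac{1-Q^{-2}z^i}{1-Q^{-1}z^i},\qquad z=e^{-\delta}.
\end{equation}
In positive characteristic the formula amounts to a count of framed parabolic bundles on $\PP^1\times\PP^1$ \cite{BFK}. It belongs to a program \cite{BK} in which Hecke algebras, Eisenstein series and Tamagawa numbers are carried over to loop groups, so that bundles on curves are replaced by bundles on surfaces.

The most basic global question in this direction is whether \eqref{siegel} has a counterpart for every surface. Our main result says that it does.

\begin{Thm}\label{mass}
For every $X,H,\Lambda$ as above,
$$|M_n(k)|=\zeta_X^*(2)\,q^{d_n}\bigl(1+O(q^{-c\sqrt n})\bigr).$$
The same formula holds for the mass $\calM(n)$ of all semistable bundles.
\end{Thm}

There is also a version with level structure along an arbitrary curve, which may be singular or non-reduced.

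\begin{Thm}\label{equi}
Let $D\subset X$ be a non-zero effective divisor, and let $V$ be a bundle on $D$ with determinant $\Lambda|_D$. The mass of pairs $(E,\phi)$, where $E$ is semistable with determinant $\Lambda$ and $c_2=n$, and $\phi:E|_D\simeq V$, equals
$$\zeta^*_{X\setminus D}(2)\,q^{d_n+3\chi(\calO_D)}\bigl(1+O(q^{-c\sqrt n})\bigr).$$
\end{Thm}

For smooth $D$, comparison with \eqref{siegel} shows that the distribution of $E|_D$ tends to the Tamagawa measure.

\subsection{The Manin-Peyre conjecture}
Let $C$ and $S$ be smooth projective geometrically connected curves over $k$, of genera $g\geq2$ and $g_S$, and let $\calK=k(S)$. Fix a line bundle $\Lambda_0$ of odd degree on $C$. The moduli space $\calN$ of stable bundles on $C$ with determinant $\Lambda_0$ is a smooth Fano variety of dimension $3g-3$, Picard number $1$ and index $2$. A point of $\calN(\calK)$ is a map $\varphi:S\to\calN$, and its anticanonical height is $h(\varphi)=\deg\varphi^*T_\calN$.

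The \emph{gap} of a line subbundle $A\subset V$ is $\deg V-2\deg A$. Let $\calZ\subset\calN(\calK)$ consist of the bundles on $C_\calK$ which have a line subbundle, defined over $\calK$, of gap at most $g-1$. This is a thin set (see the proof of Lemma \ref{thin}). For a closed point $v\in S$ let $k_v$ be its residue field and $Q_v=|k_v|$.

\begin{Thm}\label{manin}
As $h\to\infty$ through even integers, the number of $\varphi\in\calN(\calK)\setminus\calZ$ with $h(\varphi)=h$ is asymptotic to
$$q^{h+(3g-3)(1-g_S)}\,\zeta_S^*(1)\prod_{v\in S}(1-Q_v^{-1})\frac{|\calN(k_v)|}{Q_v^{3g-3}}.$$
\end{Thm}

This is the asymptotic predicted by Manin and Peyre (cf. \cite{Pe}), in the form which allows the removal of a thin set (cf. \cite{LST}). If $g=2$ and $q$ is odd, then $\calN$ is a smooth intersection of two quadrics in $\PP^5$ \cite{Ne}, and $\calZ$ is the set of points lying on a $\calK$-rational line.

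\subsection{Earlier work}
Bundles over finite fields have been counted on special surfaces. Yoshioka treated $\PP^2$, ruled surfaces and elliptic surfaces \cite{Y1,Y2,Y3}, and Mozgovoy treated ruled surfaces in any rank \cite{Mo}. Kapranov \cite{Ka} related such counts to affine Eisenstein series. Coskun and Woolf \cite{CW} proved that the motivic classes of the moduli spaces converge for rational surfaces with $KH<0$. These arguments use a fibration by curves of genus at most one, or the vanishing of obstructions. We know of no earlier asymptotic for a surface of general type.

For arbitrary complex surfaces, O'Grady \cite{OG} proved that $M_n$ is eventually irreducible, and J.~Li \cite{Li} found its first two Betti numbers. The topological counterparts of Theorem \ref{mass} are the conjectures of Atiyah-Jones \cite{AJ} and Coskun-Woolf \cite{CW}. They concern cohomology in each fixed degree, which does not determine the asymptotic number of points. We make no use of the cohomology of $M_n$.

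Castravet \cite{Ca} described the components of the space of rational curves on $\calN$ over $\mathbb C$. The circle method counts points on intersections of two quadrics over $\FF_q(t)$ in at least nine variables \cite{Vi}, whereas the case $g=2$ of Theorem \ref{manin} has six.

We treat only rank two. For a split simply connected simple group with degrees $2=d_1,\dots,d_l$ one expects the constant $\zeta_X^*(2)\prod_{i>1}\zeta_X(d_i)$, but we do not prove this.

\subsection{Idea of the proof}
We count bundles with a section, as in the classical proofs of \eqref{siegel} and in Thaddeus' work on pairs \cite{Th}. Such a pair is given by a finite subscheme of length $m$, with residues that satisfy the Cayley-Bacharach equations \cite{GH}. We detect these equations with additive characters. The trivial character contributes the Euler product of the factors \eqref{H0}, and this gives the main term. Every other character corresponds to a curve of large degree on $X$.

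The other characters cannot be discarded, since together they may exceed the main term. The same is true of the unstable bundles. However, the Riemann hypothesis for curves implies that both contributions, as functions of $m$, nearly satisfy one short linear recurrence. When $m$ is small there are no semistable bundles, so the two contributions must cancel there. The recurrence then forces them to cancel for the values of $m$ that we need.

\subsection{Organization of the paper}
Section \ref{S:local} studies some local sums, and Section \ref{S:euler} their Euler products along a curve. Bundles with a section are counted in Sections \ref{S:I} and \ref{S:II}. Theorems \ref{mass} and \ref{equi} are deduced in Section \ref{S:mass}, and Theorem \ref{manin} in Section \ref{S:manin}.

\section{Local sums}\label{S:local}

\subsection{Two generating series}
Let $\kappa$ be a field with $Q$ elements, and let $R=\kappa[[u,v]]$, with maximal ideal $\grm$. Constants in this section are absolute, and $\eta=1/50$.

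By a character we mean an additive character $\xi$ of $R$ that is trivial on a power of $\grm$. Let $I_\xi$ be the largest ideal in its kernel, and let $|\xi|=\dim_\kappa R/I_\xi$. The ideals $I_\xi$ are those with Artinian Gorenstein quotient, that is, the ideals of finite colength generated by two elements. Such an ideal of colength $j\geq1$ comes from $(1-Q^{-1})Q^j$ characters. For $f\in R$ set
$$\beta_f(z)=\sum_{\xi:\,f\in I_\xi}(z/Q^2)^{|\xi|},\qquad
\gamma_f(z)=\sum_{\xi}\xi(f)\,(z/Q^2)^{|\xi|}.$$
These are close relatives of the series attached to plane curve singularities in \cite{OS}.

Both series depend only on the ideal $(f)$. The mean of $\xi(af)$ over $a\in R^*$ is $1$ if $f\in I_\xi$. It is $-1/(Q-1)$ if $f\notin I_\xi\supset\grm f$, and it is $0$ otherwise. Write $\preceq$ for a coefficientwise bound in absolute value. Then for every $w\in\grm$
\begin{equation}\label{compare}
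\gamma_f-\beta_f\preceq\frac{\beta_{wf}-\beta_f}{Q-1},\qquad\text{and hence}\quad \gamma_f\preceq\beta_{wf}.
\end{equation}
If $f$ is a unit, then $\beta_f=1$ and $\gamma_f=1-z/Q^2$.

\begin{Lem}\label{gamma0}
The series $\gamma_0=\beta_0$ is equal to \eqref{H0}.
\end{Lem}
\begin{proof}
Choose $a,b\in R$ independently with respect to Haar measure, and let $\iota(a,b)=\dim R/(a,b)$. The probability that $(a,b)=I_\xi$ is $Q^{-2j}(1-Q^{-1})(1-Q^{-2})$ if $j=|\xi|\geq1$, and $1-Q^{-2}$ if $j=0$. So the expectation of $(Qz)^{\iota(a,b)}$ is $(1-Q^{-2})\gamma_0(z)$.

Let a bar denote reduction modulo $u$. Let $\phi_l$ be the same expectation, conditioned on $\ord\bar a=l$. If $\ord\bar b\geq l=\ord\bar a$, then $b=(\bar b/\bar a)a+ub'$, where $b'$ is again uniformly distributed, and $\iota(a,b)=l+\iota(a,b')$. If $\ord\bar b<\ord\bar a$, we exchange $a$ and $b$. This gives
$$\phi_l=z^l\phi_l+(1-Q^{-1})\sum_{i<l}z^i\phi_i,\qquad\phi_0=1.$$
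Hence $\phi_l=\prod_{i=1}^l(1-Q^{-1}z^{i-1})/(1-z^i)$. The smaller of $\ord\bar a$ and $\ord\bar b$ equals $l$ with probability $(1-Q^{-2})Q^{-2l}$. Therefore $\gamma_0=\sum_l\phi_l\,(z/Q)^l$, which is \eqref{H0} by the $q$-binomial theorem.
\end{proof}

For an ideal $I$ of colength $j$ put $\tau_i=\dim R/((I:u^i)+(u))$. Then $\tau=(\tau_0,\tau_1,\dots)$ is a partition of $j$. The $\kappa[[u]]$-module $R/I$ has the type conjugate to $\tau$. In particular it has $\tau_0$ generators, and $u^\nu\in I$ if and only if $\tau_\nu=0$. The next lemma goes back to \cite{ES}.

\begin{Lem}\label{cells}
There are $Q^{j-\tau_0}$ ideals with a given partition $\tau$. Consequently
$$\beta_{u^\nu}\preceq\prod_{i=1}^\nu(1-Q^{-1}z^i)^{-1}.$$
\end{Lem}
\begin{proof}
Fix $I'=(I:u)$. Then $I=(a)+uI'$, where $a$ is any element of $I'$ with $\bar a=v^{\tau_0}$, taken modulo $uI'$. There are $|(I':u)/I'|=Q^{\tau_1}$ choices, and the first claim follows by induction. The second follows from it, since an ideal of colength $j$ comes from at most $Q^j$ characters.
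\end{proof}

\begin{Lem}\label{uniform}
Let $f\neq0$ have multiplicity $\mu\geq1$, and let $|z|\leq Q^{\eta/(12\mu)}$. Then $\beta_f(z)$ and $\gamma_f(z)$ converge absolutely, and their absolute values are at most $\exp O(\mu Q^{\eta-1})$.
\end{Lem}
\begin{proof}
We first choose coordinates so that $\nu=\ord\bar f\leq2\mu$. Blow up repeatedly, each time at a rational point of the newest exceptional curve which lies on no older one. There are at least two such points. The multiplicities of the strict transform at these points add up to at most the previous multiplicity, so we can at least halve the multiplicity at each step. A smooth branch through the chosen points meets $f=0$ with multiplicity at most $2\mu$, and we take it to be $u=0$.

By \eqref{compare} with $w=v$, it suffices to prove that $\beta_f(|z|)\leq\exp O(\nu Q^{\eta-1})$ whenever $\ord\bar f=\nu$ and $|z|\leq Q^{\eta/(4\nu)}$. By Weierstrass preparation we may take $f$ to be a monic polynomial of degree $\nu$ in $v$ over $O=\kappa[[u]]$.

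Let $\mathsf M$ be an $O$-module of length $j$ with $i$ generators, and let $a(\mathsf M)$ be the number of ideals $I\ni f$ with $R/I\simeq\mathsf M$. Such an ideal gives an endomorphism $y$ of $\mathsf M$ with $f(y)=0$ and a cyclic vector, up to the free action of $\Aut\mathsf M$. Since $|\End\mathsf M|/|\Aut\mathsf M|\leq(1-Q^{-1})^{-i}$, we get
$$a(\mathsf M)\leq Q^j(1-Q^{-1})^{-i}\operatorname{Prob}(f(y)=0).$$

Write $\mathsf M$ as the quotient of $O^i$ by a diagonal sublattice. Lift $y$ to a random matrix $Y$ preserving this sublattice. Its diagonal entries $t_1,\dots,t_i$ are uniform in $O$ and independent of each other and of the remaining entries. If $f(y)=0$, then $|\det f(Y)|\leq Q^{-j}$. Now $\det f(Y)$ has degree at most $\nu$ in each $t_l$, and the coefficient of $(t_1\cdots t_i)^\nu$ is $1$.

If $P(t)$ is a polynomial of degree $\nu$ with leading coefficient $p_0$, then H\"older's inequality applied to its linear factors gives
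$$\int_O|P(t)|^{-\frac1{2\nu}}dt\leq|p_0|^{-\frac1{2\nu}}\int_O|t|^{-\frac12}dt=|p_0|^{-\frac1{2\nu}}\frac{1-Q^{-1}}{1-Q^{-1/2}}.$$
We apply this to $t_1,\dots,t_i$ in turn and use Markov's inequality. The result is $a(\mathsf M)\leq4^iQ^{j-j/(2\nu)}$. Lemma \ref{cells} also gives $a(\mathsf M)\leq Q^{j-i}$. A weighted geometric mean of the two bounds is
$$a(\mathsf M)\leq Q^j\,y_0^{\,i}\,Q^{-\eta j/(2\nu)},\qquad y_0=4^\eta Q^{\eta-1}<0.6 .$$
Summing over $\mathsf M$, we find
$$\beta_f(|z|)\leq\prod_{l\geq1}\bigl(1-y_0Q^{-\eta l/(4\nu)}\bigr)^{-1}\leq\exp O(\nu y_0).\qedhere$$
\end{proof}

\begin{Lem}\label{smooth}
Suppose that $\nu^4\leq Q$ and $|z|\leq Q^{\eta/\nu}$. Then $\beta_{u^\nu}(z)$ and $\gamma_{u^\nu}(z)$ are both equal to
$$1+Q^{-1}(z+\dots+z^\nu)+O(\nu^2Q^{2\eta-2}).$$
\end{Lem}
\begin{proof}
An ideal of colength at most $\nu$ contains $u^\nu$. So $\beta_{u^\nu}$ agrees with $\beta_0$ up to degree $\nu$, and by Lemma \ref{gamma0} these terms have the stated form. In the majorant of Lemma \ref{cells}, every term of higher degree involves at least two factors $Q^{-1}z^i$, so these terms are absorbed by the error. For $\gamma_{u^\nu}$ use \eqref{compare} with $w=u$.
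\end{proof}

\section{Euler products along a curve}\label{S:euler}

\subsection{The main Euler product}
Fix $U=X\setminus D$, where $D$ is an effective divisor, possibly zero. For a closed point $x$ we apply Section \ref{S:local} to $\widehat\calO_{X,x}$, with $Q_x=q^{\deg x}$ and $z_x=z^{\deg x}$. We write $[z^j]$ for the coefficient of $z^j$.

By the Lang-Weil estimate, $(1-q^2t)\sZ(U,t)$ is holomorphic and has no zeros for $|t|<q^{-3/2}$. By Lemma \ref{gamma0},
$$\bfc_U(z):=\prod_{x\in U}\gamma_0(z_x)=\prod_{i\geq1}\frac{\sZ(U,z^i/q)}{\sZ(U,z^i/q^2)}.$$
The only singularity in $|z|\leq q^{-3/4}$ is a simple pole at $z=1/q$, and there the product telescopes. Hence
\begin{equation}\label{main}
[z^j]\,\bfc_U=\zeta_U^*(2)\,q^j+O(q^{3j/4}).
\end{equation}

\subsection{The products attached to a curve}
Let $Y$ be an effective divisor with local equations $f_x$. Set
$$\bfF_Y=\prod_{x\in U}\beta_{f_x}(z_x),\qquad\bfG_Y=\prod_{x\in U}\gamma_{f_x}(z_x).$$
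Write $Y=\sum\nu_\Gamma\Gamma$, where the $\Gamma$ are prime divisors over $k$, and let $e_\Gamma$ be the number of geometric components of $\Gamma$. Put
$$\Pi_Y(z)=\prod_\Gamma\prod_{i=1}^{\nu_\Gamma}(1-z^{ie_\Gamma}).$$

\begin{Prop}\label{euler}
Let $N$ be large. Suppose that $YH=O(N)$ and that $\mult_xY\leq\mu$ for all $x$, where $\mu\geq1$. Then $\Pi_Y\bfF_Y$ and $\Pi_Y\bfG_Y$ are holomorphic on the disc $|z|\leq q^{\eta/(12\mu)}$, and are bounded there by $\exp O(N^{11/10})$.

In particular, whatever the singularities of $Y$, the coefficients of $\bfF_Y$ and $\bfG_Y$ in degrees $O(N^2)$ are bounded by $\exp O(N^{11/10})$.
\end{Prop}
\begin{proof}
Let $\Gamma$ be a prime divisor of degree $\delta=\Gamma H$. Choose two homogeneous coordinates whose ratio is not constant on $\Gamma$. The $q^r+1$ members of their pencil which are defined over $\FF_{q^r}$ contain every point of $X(\FF_{q^r})$. So by B\'ezout's theorem
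\begin{equation}\label{bezout}
\sum_{x\in X(\FF_{q^r})}\mult_x\Gamma\leq\delta(q^r+1).
\end{equation}
Let $\epsilon_r=e_\Gamma$ if $e_\Gamma$ divides $r$, and $\epsilon_r=0$ otherwise. Weil's theorem for the normalization of $\Gamma$, combined with \eqref{bezout}, gives
$$q^{-r}|\Gamma(\FF_{q^r})|-\epsilon_r=O\bigl(\min(\delta,\delta^2q^{-r/2})\bigr).$$
For $i\leq\nu_\Gamma$ we have $|z^i|\leq q^\eta$ on our disc. Thus
$$\log\bigl((1-z^{ie_\Gamma})\sZ(\Gamma,z^i/q)\bigr)=\sum_{r\geq1}\bigl(q^{-r}|\Gamma(\FF_{q^r})|-\epsilon_r\bigr)\frac{z^{ir}}r=O(\delta^{1+2\eta}).$$
Put $\Theta=\prod_{\Gamma\not\subset D}\prod_{i\leq\nu_\Gamma}\sZ(\Gamma,z^i/q)$. It follows that $\Pi_Y\Theta$ is holomorphic on the disc and bounded by $\exp O(N^{1+2\eta})$. The function $\sZ(U,z/q^2)^{-1}$ is holomorphic and bounded there as well.

It remains to bound $\bfF_Y/\Theta$ and $\bfG_Y\,\sZ(U,z/q^2)/\Theta$. These are Euler products over the points of $Y$. Write $\mu_x=\mult_xY$. By Lemma \ref{uniform}, each factor is at most $\exp O(\mu_xQ_x^{\eta-1})$ in absolute value. We divide the points into three groups.
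\begin{enumerate}
\item The points with $Q_x\leq N^5$. By \eqref{bezout} they contribute at most $\exp O(N^{1+5\eta})$.
\item The remaining singular points of $Y_{\rm red}$, and the remaining points where a component $\Gamma\not\subset D$ meets $D$. There are $O(N^2)$ of them, and together they contribute $O(1)$.
\item All other points. Here Lemma \ref{smooth} shows that the factor is $1+O(\mu_x^2Q_x^{2\eta-2})$. By \eqref{bezout} their product converges uniformly and is $O(1)$.
\end{enumerate}
This proves the first assertion. For the second, note that $\Pi_Y$ has $O(N)$ factors, and apply Cauchy's formula on the circle $|z|=1-N^{-2}$.
\end{proof}

\section{Bundles with a section, Part I}\label{S:I}

In this section and the next one, $U=X$.

\subsection{Numerical preliminaries}
For a line bundle $A$ put $\|A\|=AH/\sqrt{H^2}$. Then $A^2\leq\|A\|^2$ by the Hodge index theorem. Restricting successive twists of $A$ to a smooth hyperplane section, we get
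\begin{equation}\label{h0}
h^0(A)\leq\tfrac12\|A\|^2+O(\|A\|+1)\qquad\text{if }\|A\|\geq0.
\end{equation}
If $B$ is effective and $A$ is fixed, then $AB=O(\|B\|)$, because $jH\pm A$ is ample for large $j$. So the effective divisors with $\|B\|=b$ lie in polynomially many linear equivalence classes, and their number is at most $q^{b^2/2+O(b)}$.

We also need a weak form of Bogomolov's inequality, valid in every characteristic: \emph{$\Delta$ is bounded below on semistable bundles with determinant $\Lambda$.} Indeed, a semistable bundle of bounded slope with a non-zero section is an extension of two rank one sheaves whose degrees are bounded above. So $h^0(E)$ and $h^2(E)$ are bounded, while $\chi(E)=-\Delta/4+O(1)$.

Let $P(L,m)$ be the mass of pairs $(E,s)$, where $E$ has determinant $L$ and $c_2=m$, and $s$ is a section with finitely many zeros. No stability is imposed.

\begin{Lem}\label{fourier}
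For every line bundle $L$,
$$P(L,m)=q^{2m-\chi(L+K)}\,[z^m]\Bigl(\bfc_X+\sum_{0\neq\ell\in H^0(L+K)}\bfG_{\dv\ell}\Bigr).$$
Moreover, with $\Delta=4m-L^2$,
\begin{equation}\label{crude}
P(L,m)=O\bigl(q^{\frac34\Delta+\frac14L^2-\frac12LK+h^0(L+K)}\bigr).
\end{equation}
\end{Lem}
\begin{proof}
A pair is the same as a subscheme $Z$ of length $m$ together with a locally free extension $0\to\calO\to E\to I_Z(L)\to0$. Its automorphism group is $H^0(-L)$. Serre duality gives an exact sequence
$$0\to H^1(-L)\to\Ext^1(I_Z(L),\calO)\to H^0((L+K)|_Z)^*\to H^0(L+K)^*.$$
Fix a non-trivial additive character $\psi$ of $k$. It identifies the third term with the collections $\xi=(\xi_x)$ of local characters that are trivial on $I_Z$. The extension is locally free if and only if $I_\xi=I_Z$.

So $P(L,m)$ is $q^{h^1(-L)-h^0(-L)}$ times the number of $\xi$ of total length $m$ that are trivial on $H^0(L+K)$. Averaging $\prod_x\xi_x(\ell)$ over $\ell\in H^0(L+K)$ detects this condition and gives the formula. Dropping the condition and using \eqref{main} gives \eqref{crude}.
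\end{proof}

\subsection{Semistable bundles}\label{decomp}
From now on $N$ is a large integer, $L=\Lambda+2NH$ and $\lambda=\|L\|$. Thus $\lambda\asymp N$ and $L^2=\lambda^2+O(1)$. Let $\Sigma(m)$ be the mass of pairs $(E,s)$, where $E$ is semistable with determinant $L$ and $c_2=m$, and $s\neq0$.

For each effective divisor $B$ fix an equation $f_B\in H^0(B)$, and put
$$L_B=L-2B,\qquad m_B=m-B(L-B).$$
These are the Chern classes of $E(-B)$. Every non-zero section of $E$ can be written uniquely as $f_Bs'$, where $s'$ has finitely many zeros. So $\sum_{L_BH\geq0}P(L_B,m_B)$ counts all pairs with $E$ semistable. It also counts the pairs in which $E$ is unstable and $s$ does not lie in the destabilizing line subsheaf.

For a pair of the second kind, $s$ gives a non-zero section of the double dual of the destabilizing quotient. Its divisor $B$ satisfies $L_BH>0$. The pair is then the same as a locally free extension
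$$0\to\calO(L-B)\to E\to I_Z(B)\to0,$$
with $Z\subset B$ of length $m_B$, together with a lift $s$ of $f_B$. Let $W_B(m)$ be the mass of these data. We have shown that
\begin{equation}\label{exact}
\Sigma(m)=\sum_{L_BH\geq0}P(L_B,m_B)-\sum_{L_BH>0}W_B(m).
\end{equation}
Counting extensions as in Lemma \ref{fourier}, we get
\begin{equation}\label{W}
W_B(m)\leq q^{2m_B-\chi(L_B)+h^2(L_B)+h^0(L-B)}\,[z^{m_B}]\,\bfF_B.
\end{equation}
Equality holds if $H^2(L_B)=H^1(L-B)=0$, since then every $\xi$ occurs and $f_B$ always lifts.

\section{Bundles with a section, Part II}\label{S:II}

\begin{Prop}\label{moment}
Uniformly for $\lambda^2/5\leq m\leq\lambda^2$,
$$\Sigma(m)=\zeta_X^*(2)\,q^{3m-\chi(L+K)}\bigl(1+O(q^{-cN})\bigr)+O\bigl(q^{2m-cN^{6/5}}\bigr).$$
\end{Prop}

The proof takes up the rest of this section. We insert Lemma \ref{fourier} into \eqref{exact}. Write $b=\|B\|$, so that $b\leq\lambda/2$. We call a quantity \emph{negligible} if it is $O(q^{2m-cN^{6/5}})$.

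\subsection{Step 1: the main term}
Let $\Sigma_0(m)$ be the sum of the terms involving $\bfc_X$. By \eqref{main}, the term with $B=0$ is
$$\zeta_X^*(2)\,q^{3m-\chi(L+K)}(1+O(q^{-m/4})).$$
The term of any other $B$, divided by this one, is $O(q^{-BL+B^2+BK})$. The sum of these ratios over all $B$ with a given value of $b>0$ is at most
$$q^{-b\lambda+\frac32b^2+O(b)}\leq q^{-b\lambda/4+O(b)}.$$
Hence $\Sigma_0(m)$ is the first term in Proposition \ref{moment}.

\subsection{Step 2: large divisors}
By Riemann-Roch, both $2m_B-\chi(L_B+K)$ and $2m_B-\chi(L_B)$ are equal to $2m-\lambda^2/2+O(N)$. Also $h^2(L_B)=O(1)$. By Proposition \ref{euler}, the term of a pair $(B,\ell)$ with $\ell\neq0$ is therefore at most
\begin{equation}\label{weight}
q^{2m-\lambda^2/2+O(N^{11/10})}
\end{equation}
in absolute value. Likewise $W_B(m)$ is at most $q^{h^0(L-B)}$ times \eqref{weight}.

For a given $b$, the estimate \eqref{h0} bounds the number of pairs $(B,\ell)$ and the sum $\sum_Bq^{h^0(L-B)}$ by
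$$q^{\frac12b^2+\frac12(\lambda-2b)^2+O(N)}\quad\text{and}\quad q^{\frac12b^2+\frac12(\lambda-b)^2+O(N)}$$
respectively. Both are at most $q^{\lambda^2/2-b\lambda/2+O(N)}$.

Put $J=\lfloor N^{1/5}\rfloor$, and call $B$ \emph{small} if $BH\leq J$. We have shown that, apart from $\Sigma_0$, the divisors which are not small make a negligible contribution.

If $B$ is small, then $jH-B$ is nef for some $j=O(J)$. By Fujita's vanishing theorem \cite{Fu}, the line bundles $L-B$, $L_B$ and $L_B+K$ then have no higher cohomology, so \eqref{W} is an equality. The same theorem shows that $L_B+K-NH$ is $0$-regular, and hence globally generated.

\subsection{Step 3: bad curves}
Let $B$ be small. Call a non-zero $\ell\in H^0(L_B+K)$ \emph{good} if $Y=\dv\ell$ satisfies the following conditions.
\begin{enumerate}
\item $Y=Y_0+Y_1$, where $Y_1$ is geometrically integral and $Y_0H\leq J$.
\item $\mult_xY\leq N^{3/5}$ for all $x$.
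\end{enumerate}
We claim that at most $q^{\lambda^2/2-cN^{6/5}}$ sections are not good. There are three cases.

Suppose that no prime component of $Y$ has degree at least $YH-J$. Then $Y=Y'+Y''$, where both divisors have degree at least $J$. Since $\|Y'\|+\|Y''\|\leq\lambda+O(1)$, there are at most $q^{\lambda^2/2-cJ\lambda+O(N)}$ such $Y$.

Suppose that there is such a prime component and that it has $e\geq2$ geometric components. It is determined by a divisor on $X\otimes\FF_{q^e}$ of norm at most $(\lambda+O(1))/e$. These divisors lie in at most $N^{O(1)}q^{O(e)}$ classes, and $e=O(N)$. By \eqref{h0} there are at most $q^{\lambda^2/4+O(N)}$ such $Y$.

Finally suppose that (1) holds and that (2) fails at $x$. Then $\mult_xY_1\geq N^{3/5}/2$. The arithmetic genus of $Y_1$ is $O(N^2)$, so $\deg x=O(N^{4/5})$, and there are $q^{O(N^{4/5})}$ possible points $x$. Since $L_B+K-NH$ is globally generated, each of them imposes at least $N^{6/5}/2$ linear conditions on $\ell$.

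This proves the claim. There are $q^{O(J^2)}$ small divisors, so by \eqref{weight} the sections which are not good make a negligible contribution.

\subsection{Step 4: the recurrence}
The remaining terms of \eqref{exact} add up to $q^{2m}T_m$, where $T_m=[z^m]T$ and
$$T(z)=\sum_{B\text{ small}}(z/q^2)^{B(L-B)}\Bigl(q^{-\chi(L_B+K)}\sum_{\ell\text{ good}}\bfG_{\dv\ell}-q^{h^0(L-B)-\chi(L_B)}\bfF_B\Bigr).$$
This series does not depend on $m$. Steps 2 and 3 give
\begin{equation}\label{three}
\Sigma(m)=\Sigma_0(m)+q^{2m}T_m+O(q^{2m-cN^{6/5}}).
\end{equation}

Consider the polynomial
$$\Pi(z)=(1-z)\prod_{j=1}^J(1-z^j)^J.$$
It has $a=J^2+1$ factors and degree $O(N^{3/5})$. For every divisor $Y$ that occurs in $T$, the factors of $\Pi_Y$ are among those of $\Pi$, and the multiplicities of $Y$ are at most $N^{3/5}$. By the estimates of Step 2, the numerical coefficients in $T$ have total size $q^{O(N)}$. Also $0\leq B(L-B)=O(N^{6/5})$.

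Proposition \ref{euler} now shows that $\Pi T$ is holomorphic on $|z|\leq q^{cN^{-3/5}}$ and is bounded there by $\exp O(N^{11/10})$. Let $m_1=\lceil\lambda^2/5\rceil$. By Cauchy's formula,
\begin{equation}\label{rec}
[z^m]\,\Pi T=O(q^{-cN^{7/5}})\qquad\text{for }m\geq m_1.
\end{equation}

\subsection{Step 5: the initial values}
Let $m_1\leq m\leq m_1+\deg\Pi$. Then $4m-L^2\leq-\lambda^2/6$, so there are no semistable bundles and $\Sigma(m)=0$. By Step 1,
$$q^{-2m}\Sigma_0(m)=O(q^{m-\chi(L+K)})=O(q^{-cN^2}).$$
So \eqref{three} gives $T_m=O(q^{-cN^{6/5}})$ for these $m$.

Put $T^+=\sum_{m\geq m_1}T_mz^m$. The coefficients of $\Pi T^+$ vanish in degrees below $m_1$. In the next $\deg\Pi$ degrees they are $O(2^aq^{-cN^{6/5}})$, by what we have just proved. In all higher degrees they are those of $\Pi T$, to which \eqref{rec} applies.

The coefficients of $1/\Pi$ up to degree $\lambda^2$ are non-negative and add up to at most $(\lambda^2+1)^a$. Since $a=O(N^{2/5})$, we conclude that $T_m=O(q^{-cN^{6/5}})$ for all $m_1\leq m\leq\lambda^2$. Together with \eqref{three} and Step 1, this proves Proposition \ref{moment}.\qed

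\section{Proof of Theorem \ref{mass} and Theorem \ref{equi}}\label{S:mass}

\subsection{Removing the section}\label{remove}
Let $n$ be large, and let $E$ run over the semistable bundles with determinant $\Lambda$ and $c_2=n$. Put
$$\chi_N=\chi(E(NH)),\qquad m=c_2(E(NH))=(\Delta+L^2)/4.$$
Riemann-Roch gives
\begin{equation}\label{RR}
3m-\chi(L+K)=d_n+\chi_N.
\end{equation}
Let $N_0$ be the least positive integer with $\chi_{N_0}>0$. Then $N_0\asymp\sqrt n$. Take $N=N_0+j$, where $j\geq1$ is fixed. Then $\chi_N\asymp N$ and $m=\lambda^2/2+O(N)$. So $2m=d_n+\chi_N+O(N)$, and Proposition \ref{moment} becomes
$$\Sigma(m)=\zeta_X^*(2)\,q^{d_n+\chi_N}(1+O(q^{-c\sqrt n})).$$

By semistability $H^2(E(NH))=0$ for $N\geq N_0$. Define
$$\mathcal X_N=\sum_E\frac{q^{h^1(E(NH))}-1}{|\Aut E|}.$$
Then $q^{\chi_N}(\calM(n)+\mathcal X_N)=\calM(n)+\Sigma(m)$. The groupoid counted by $\Sigma(m)$ has finite mass, and every $E(NH)$ has a non-zero section, so all these quantities are finite. Since $\mathcal X_N\geq0$, we first get $\calM(n)=O(q^{d_n})$, and then
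\begin{equation}\label{MX}
\calM(n)+\mathcal X_N=\zeta_X^*(2)\,q^{d_n}(1+O(q^{-c\sqrt n})).
\end{equation}

The bundle $E(N_0H)$ has a non-zero section. Its restriction to a general hyperplane section $C_0$ over $\bar k$ is therefore an extension of two line bundles, and by semistability both have non-negative degree. So $E(NH)|_{C_0}$ is $0$-regular for $j\geq j_0$, where $j_0$ depends only on $(X,H)$. By Mumford's lemma \cite[Lecture 14]{Mu}, from that point on $h^1(E(NH))$ decreases strictly with $N$ until it vanishes. Hence $\mathcal X_{N+1}\leq\mathcal X_N/q$.

On the other hand, \eqref{MX} for $N$ and $N+1$ gives $\mathcal X_N-\mathcal X_{N+1}=O(q^{d_n-c\sqrt n})$. Therefore
\begin{equation}\label{XN}
\mathcal X_N=O(q^{d_n-c\sqrt n})\qquad\text{for each fixed }j\geq j_0.
\end{equation}
By \eqref{MX}, this proves the formula for $\calM(n)$.

\subsection{End of the proof of Theorem \ref{mass}}
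Since $k$ has trivial Brauer group, $|M_n(k)|$ is the mass of the geometrically stable bundles. It remains to bound the mass of the other semistable bundles.

Suppose that $E$ has a saturated line subsheaf $A$ over $k$ with the same slope as $E$. Then $E(-A)$ is counted by $P(L',m')$, where $L'=\Lambda-2A$ and $L'H=0$. The intersection form is negative definite on $H^\perp$, and $h^0(L'+K)=O(1)$. Summing \eqref{crude} over $A$, we find that such bundles have mass $O(q^{3\Delta/4})$.

If there is such a subsheaf over $\bar k$ but not over $k$, then it is not unique. So $E_{\bar k}=A\oplus A'$, with $(A-A')H=0$ and $(A-A')^2=-\Delta$. In this case $E$ is the direct image of the line bundle $A$ from $X\otimes\FF_{q^2}$. The number of such $A$ is bounded by a polynomial in $n$.\qed

\subsection{Proof of Theorem \ref{equi}}
Let $U=X\setminus D$ and $V_N=V(NH)$. For large $N$ the bundle $V_N$ has a nowhere vanishing section $s_0$. To construct it, take sections $\sigma_1,\sigma_2$ of a fixed twist of $V$ which have no common zero and are independent outside a finite set $\Omega$. Put $s_0=a\sigma_1+b\sigma_2$. Here $a$ is a monomial in two fixed sections of consecutive powers of $H|_D$, whose zeros are finite in number and avoid $\Omega$. The section $b$ is chosen by interpolation at these zeros and at $\Omega$.

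The pair $(V_N,s_0)$ is an extension of $L|_D$ by $\calO_D$. Let $\theta\in H^1(D,-L)$ be its class. Since $H^0(D,-L)=0$, this pair has no automorphisms. So the triples $(E,\phi,s)$ with $\phi:E|_D\simeq V_N$ and $\phi(s|_D)=s_0$ form a full subgroupoid of the pairs $(E,s)$. Let $\Sigma'(m)$ be the mass of those with $E$ semistable. We restrict \eqref{exact} to this subgroupoid and repeat Section \ref{S:II}.

The terms in which $B$ is not small are bounded by the corresponding unrestricted terms. By Steps 1 and 2, their sum is
$$O\bigl(q^{3m-\chi(L+K)-cN^{6/5}}+q^{2m-cN^{6/5}}\bigr).$$
For small $B$ the terms $W_B$ disappear. Indeed, they would give a non-zero map from $\Lambda+NH-B$ to $V$ on a reduced component of $D$, and this is impossible for large $N$.

In the terms $P(L_B,m_B)$, both $B$ and the zero scheme $Z$ must be disjoint from $D$, and the extension must restrict to $\theta$. We have an exact sequence
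$$0\to I_Z(L_B+K)\to\calO(L_B+K+D)\to(L_B+K)|_Z\oplus(\omega_D\otimes L)\to0,$$
and $L_B+K+D$ has no higher cohomology. By duality, $\Ext^1(I_Z(L_B),\calO)$ is the annihilator of $H^0(L_B+K+D)$ in
$$H^0((L_B+K)|_Z)^*\oplus H^1(D,-L).$$
Up to sign, the second coordinate is restriction to $D$. So Lemma \ref{fourier} is replaced by the formula
$$q^{2m_B-\chi(L_B+K+D)}\,[z^{m_B}]\Bigl(\bfc_U+\sum_{0\neq\ell\in H^0(L_B+K+D)}\psi(\pm\langle\theta,\ell\rangle)\,\bfG_{\dv\ell}\Bigr),$$
where the Euler products are taken over $U$.

The new coefficients have absolute value $1$ and do not depend on $m$. Section \ref{S:euler} was written for arbitrary $U$, and $\Sigma'(m)=0$ whenever $\Sigma(m)=0$. Thus the five steps apply with $K+D$ in place of $K$, and they give
$$\Sigma'(m)=\zeta_U^*(2)\,q^{3m-\chi(L+K+D)}(1+O(q^{-cN}))+O(q^{2m-cN^{6/5}}).$$

Now return to bundles with determinant $\Lambda$ and $c_2=n$. Choose $N$ so that \eqref{XN} holds for the bundles $E(-D)$. Then $m=\lambda^2/2+O(N)$ as before. Put $\chi'=\chi(E(NH-D))$. By \eqref{RR} and Riemann-Roch on $D$,
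$$3m-\chi(L+K+D)=d_n+3\chi(\calO_D)+\chi'.$$
Given $(E,\phi)$, let $h^1=h^1(E(NH-D))$. The number of sections of $E(NH)$ which restrict to $s_0$ is $q^{\chi'}$ if $h^1=0$. In any case it is either $0$ or $q^{\chi'+h^1}$. So it differs from $q^{\chi'}$ by at most $q^{\chi'}(q^{h^1}-1)$. Each $E$ has at most $|\Aut V|$ framings $\phi$. By \eqref{XN}, the mass of the pairs $(E,\phi)$ is therefore $q^{-\chi'}\Sigma'(m)+O(q^{d_n-c\sqrt n})$.\qed

\section{Proof of Theorem \ref{manin}}\label{S:manin}

Let $C_v=C\otimes k_v$. We call a bundle of odd degree on $C$ over a field $k'$ \emph{admissible} if it has no line subbundle over $k'$ of gap at most $g-1$. An admissible bundle is stable, and $\calN(\calK)\setminus\calZ$ is the set of admissible points.

\begin{Lem}\label{thin}
For infinitely many $v$, the set $\calN(k_v)$ contains at least $cQ_v^{3g-3}$ admissible points.
\end{Lem}
\begin{proof}
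The pairs $(V,A)$ with $V$ stable and $A\subset V$ of gap $e\geq1$ form an open subset of a projective bundle over a component of $\Pic C$. Its dimension is $2g+e-2$. For $e<g-1$ its image in $\calN$ is therefore not dense.

The gap $e=g-1$ occurs only for even $g$. The tangent space to the fibre of $(V,A)\mapsto V$ is $H^0(\Lambda_0-2A)$, which vanishes for general $A$. So this map is generically \'etale. By the Porteous formula on $\Pic C$ its degree is $2^g$ (cf. \cite{Ox}), and its source is geometrically irreducible. Let $\deg v$ be large and divisible by a suitable fixed integer. Then the Chebotarev theorem and Jordan's theorem on permutations without fixed points (cf. \cite{Se}) show that a positive proportion of $\calN(k_v)$ has no rational preimage. The lemma now follows from the Lang-Weil estimate.
\end{proof}

\subsection{Reduction to bundles on a surface}
Let $X=C\times S$. Let $f$ and $\sigma$ be the numerical classes of the geometric fibres of $X\to S$ and $X\to C$, and take $H$ proportional to $f+\sigma$. For $M\in\Pic S$ let $\calE(M,h)$ be the groupoid of bundles on $X$ with determinant $\Lambda_0\boxtimes M$, with $\Delta=h$, and with admissible generic fibre. Up to twisting, only finitely many $M$ occur.

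There is a universal bundle on $C\times\calN$. So maps $S\to\calN$ correspond to bundles on $X$ that are stable on every $C_v$, taken modulo the free action of $\Pic S$. By Riemann-Roch the height of the map is $\Delta$. The class of $h$ modulo $4$ determines $\deg M$ modulo $2$.

It follows that the number in Theorem \ref{manin} is an average over the line bundles $M$ of one suitable degree. The quantity averaged is the mass of those $E\in\calE(M,h)$ which are stable on every $C_v$. We compute this mass for a fixed $M$. Note that $d_n=h+(3g-3)(1-g_S)$.

By Theorems \ref{mass} and \ref{equi}, the restrictions of a random semistable $E$ to finitely many fibres $C_v$ become independent as $h\to\infty$. In the limit, a bundle $V$ on $C_v$ occurs with probability
$$\bigl(|\Aut V|\,Q_v^{3g-3}\zeta_{C_v}(2)\bigr)^{-1}.$$
These probabilities add up to $1$ by \eqref{siegel}, so the convergence holds for arbitrary sets of bundles. In particular $E|_{C_v}$ is stable with limiting probability
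$$\pi_v=\frac{|\calN(k_v)|}{Q_v^{3g-3}\zeta_{C_v}(2)}.$$
This is positive, because a non-split extension of gap $1$ is stable.

\subsection{Step 1: unstable bundles with admissible generic fibre}
Let $E\in\calE(M,h)$ be unstable, with destabilizing subsheaf $A$, and let $L'=\det E-2A$. Put $e=L'f$ and $t=-L'\sigma$. Admissibility gives $e\geq g$, and instability gives $t>e$.

By the Hodge index theorem $L'^2=-2et-y$ with $y\geq0$. Since $c_2(E(-A))\geq0$, we have $2et+y\leq h$. Hence $e\leq\sqrt h$, and there are only polynomially many $A$. Moreover $h^0(L'+K)=O(1)$ and $-\frac12L'K=(g-1)t+O(e)$. So the exponent in \eqref{crude} is at most
$$\tfrac34h+t\bigl(g-1-\tfrac e2\bigr)+O(\sqrt h)\leq\bigl(1-\tfrac1{2g}\bigr)h+O(\sqrt h),$$
where we used $t\leq h/(2e)$ and $e\geq g$.

Thus the unstable members of $\calE(M,h)$ have mass $o(q^h)$. Together with Theorem \ref{mass}, this shows that $\calE(M,h)$ has mass $O(q^h)$, uniformly in $M$ and $h$. Bounded values of $h$ cause no trouble, since the mass is finite for each $h$ and is zero for $h\ll0$.

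\subsection{Step 2: semistable bundles with inadmissible generic fibre}
A line subbundle of the generic fibre extends to a saturated line subsheaf of $E$. Its restriction to $C_v$ is a non-zero map from a line bundle of the same degree. So if the generic fibre is not admissible, then no $E|_{C_v}$ is admissible.

By Lemma \ref{thin} and independence, the limiting probability of this event is at most $(1-c)^r$ for every $r$. Hence these bundles have mass $o(q^h)$.

\subsection{Step 3: fibres of large degree}
Let $u_v$ be the supremum, over $M$ and $h$, of $q^{-h}$ times the mass of those $E\in\calE(M,h)$ for which $E|_{C_v}$ is unstable. By Step 1 it is finite. We claim that
\begin{equation}\label{tail}
u_v=O(Q_v^{-2}).
\end{equation}
We may assume that $Q_v$ is large.

We use an elementary modification, as in \cite{OG,Y2}. Let $E|_{C_v}$ have a destabilizing subbundle of gap $-e$, where $e\geq1$ is odd. Let $E'$ be the kernel of the map from $E$ to the quotient line bundle. Then $E'\in\calE(M-v,\,h-2e\deg v)$. The bundle $E$ is recovered from $E'$ and a line subbundle of gap $e$ in $V'=E'|_{C_v}$. Let $n_e(V')$ be the number of such subbundles.

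Two different subbundles of gap $e$ coincide along a divisor of degree $e$. So such a subbundle is determined by its fibre at a closed point of degree $e+1$, and $n_e(V')\leq Q_v^{e+1}+1$. The values $e\geq3$ therefore contribute $O(\sum_{e\geq3}Q_v^{-2e}Q_v^{e+1})=O(Q_v^{-2})$ to $u_v$.

For $e=1$, fix one subbundle $A_1$, and let $L_1=\det V'-2A_1$, which has degree $1$. Let $\theta\in H^1(-L_1)$ be the extension class. Any other subbundle of gap $1$ is a lift of $(V'/A_1)(-x)$ for some $x\in C_v(k_v)$. Such a lift exists only if $\theta$ maps to zero in $H^1(x-L_1)$, and the lifts then form a torsor under $H^0(x-L_1)$. This group is non-zero for at most one $x$, and in that case it has $Q_v$ elements. So $n_1(V')=O(Q_v)$.

If $V'$ is stable, then $\theta\neq0$. In this case $\theta$ must be a non-zero multiple of evaluation at $x$ on $H^0(\omega_C+L_1)$, and $H^0(x-L_1)=0$. The linear system $|\omega_C+L_1|$ has degree $2g-1$ and dimension $g-1\geq1$, so there are at most $2g-1$ such points $x$. Hence $n_1(V')\leq2g$.

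Altogether $u_v\leq O(Q_v^{-2})+O(Q_v^{-1})u_v$, which proves \eqref{tail}.

\subsection{End of the proof}
By Steps 1 and 2, the groupoid $\calE(M,h)$ and the groupoid of semistable bundles differ by mass $o(q^h)$. So the members of $\calE(M,h)$ that are stable on all fibres of degree at most $r$ have mass
$$q^{d_n}\Bigl(\zeta_X^*(2)\prod_{\deg v\leq r}\pi_v+o(1)\Bigr).$$
By \eqref{tail}, imposing stability on the remaining fibres removes mass $O(q^{h-r})$. The same estimate gives $1-\pi_v=O(Q_v^{-2})$, so $\prod_v\pi_v$ converges to a positive number. Letting $r\to\infty$, we obtain the asymptotic $q^{d_n}\zeta_X^*(2)\prod_v\pi_v$.

Finally,
$$\frac{\zeta_X(s)}{\zeta_S(s-1)}=\prod_v(1-Q_v^{1-s})\zeta_{C_v}(s),$$
and this product converges absolutely near $s=2$. Therefore
$$\zeta_X^*(2)\prod_v\pi_v=\zeta_S^*(1)\prod_v(1-Q_v^{-1})\frac{|\calN(k_v)|}{Q_v^{3g-3}},$$
which is the constant in Theorem \ref{manin}.\qed

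\begin{thebibliography}{BGKP}
\bibitem[AJ]{AJ} M.~Atiyah and J.~Jones, \emph{Topological aspects of Yang-Mills theory}, Comm. Math. Phys. 61 (1978).
\bibitem[BFK]{BFK} A.~Braverman, M.~Finkelberg and D.~Kazhdan, \emph{Affine Gindikin-Karpelevich formula via Uhlenbeck spaces}, Springer Proc. Math. 9 (2012).
\bibitem[BGKP]{BGKP} A.~Braverman, H.~Garland, D.~Kazhdan and M.~Patnaik, \emph{An affine Gindikin-Karpelevich formula}, Contemp. Math. 610 (2014).
\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, \emph{Representations of affine Kac-Moody groups over local and global fields: a survey of some recent results}, arXiv:1205.0870.
\bibitem[BKP]{BKP} A.~Braverman, D.~Kazhdan and M.~Patnaik, \emph{Iwahori-Hecke algebras for $p$-adic loop groups}, Invent. Math. 204 (2016).
\bibitem[Ca]{Ca} A.-M.~Castravet, \emph{Rational families of vector bundles on curves}, Internat. J. Math. 15 (2004).
\bibitem[CW]{CW} I.~Coskun and M.~Woolf, \emph{The stable cohomology of moduli spaces of sheaves on surfaces}, J. Differential Geom. 121 (2022).
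\bibitem[ES]{ES} G.~Ellingsrud and S.~A.~Str{\o}mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).
\bibitem[Fu]{Fu} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[GH]{GH} P.~Griffiths and J.~Harris, \emph{Residues and zero-cycles on algebraic varieties}, Ann. of Math. 108 (1978).
\bibitem[HN]{HN} G.~Harder and M.~S.~Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).
\bibitem[Ka]{Ka} M.~Kapranov, \emph{The elliptic curve in the S-duality theory and Eisenstein series for Kac-Moody groups}, arXiv:math/0001005.
\bibitem[LST]{LST} B.~Lehmann, A.~K.~Sengupta and S.~Tanimoto, \emph{Geometric consistency of Manin's conjecture}, Compos. Math. 158 (2022).
\bibitem[Li]{Li} J.~Li, \emph{The first two Betti numbers of the moduli spaces of vector bundles on surfaces}, Comm. Anal. Geom. 5 (1997).
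\bibitem[Mo]{Mo} S.~Mozgovoy, \emph{Invariants of moduli spaces of stable sheaves on ruled surfaces}, arXiv:1302.4134.
\bibitem[Mu]{Mu} D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59 (1966).
\bibitem[Ne]{Ne} P.~Newstead, \emph{Stable bundles of rank 2 and odd degree over a curve of genus 2}, Topology 7 (1968).
\bibitem[OG]{OG} K.~O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996).
\bibitem[OS]{OS} A.~Oblomkov and V.~Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link}, Duke Math. J. 161 (2012).
\bibitem[Ox]{Ox} W.~Oxbury, \emph{Varieties of maximal line subbundles}, Math. Proc. Cambridge Philos. Soc. 129 (2000).
\bibitem[Pe]{Pe} E.~Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. 152 (2012).
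\bibitem[Se]{Se} J.-P.~Serre, \emph{On a theorem of Jordan}, Bull. Amer. Math. Soc. 40 (2003).
\bibitem[Th]{Th} M.~Thaddeus, \emph{Stable pairs, linear systems and the Verlinde formula}, Invent. Math. 117 (1994).
\bibitem[Vi]{Vi} P.~Vishe, \emph{Rational points on complete intersections over $\FF_q(t)$}, Proc. London Math. Soc. 126 (2023).
\bibitem[Y1]{Y1} K.~Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank 2 on $\PP^2$}, J. Reine Angew. Math. 453 (1994).
\bibitem[Y2]{Y2} K.~Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface}, Math. Ann. 302 (1995).
\bibitem[Y3]{Y3} K.~Yoshioka, \emph{Numbers of $\FF_q$-rational points of the moduli of stable sheaves on elliptic surfaces}, Lecture Notes in Pure and Appl. Math. 179 (1996).
\end{thebibliography}
\end{document}
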